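\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{hyperref}

\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\Hol}{Hol}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Kc}{\mathcal K}
\newcommand{\vs}{\mathbf s}
\newcommand{\vb}{\mathbf b}
\newcommand{\vd}{\mathbf d}
\newcommand{\vm}{\mathbf m}
\newcommand{\vk}{\boldsymbol\kappa}
\newcommand{\vsi}{\boldsymbol\sigma}
\newcommand{\vbe}{\boldsymbol\beta}
\newcommand{\vga}{\boldsymbol\gamma}
\newcommand{\dd}{\mathrm d}
\newcommand{\dl}{\mathrm d_L}
\newcommand{\dr}{\mathrm d_R}
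\newcommand{\eps}{\varepsilon}
\newcommand{\T}{^{\mathsf T}}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{oss}[teo]{Remark}
\numberwithin{equation}{section}

\title[Sharp bounds for Bergman projectors]{Sharp bounds for Bergman projectors on homogeneous Siegel domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the range of $L^p$ boundedness of the weighted Bergman projectors on the tube domain over any irreducible symmetric cone. This confirms a conjecture stated by B\'ekoll\'e, Bonami, Garrig\'os, Ricci and Sehba, which was known for Lorentz cones. We also find the sharp mixed-norm range on these domains, and the sharp $L^p$ range for the unweighted projector on every homogeneous tube domain.

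These results follow from a sufficient and a necessary condition valid on all homogeneous Siegel domains of type II. For $p$ in an explicit interval around $2$ the two conditions coincide for all weights. The main tool is a decoupling inequality for homogeneous cones of arbitrary rank. In addition, we characterize the boundedness of the positive Bergman operators for all vector weights.
\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to decide when the Bergman projectors $P_{\vs'}$ of a homogeneous Siegel domain $D$ are bounded on the mixed-norm spaces $L^{p,q}_{\vs}(D)$. Calzi and Peloso~\cite{CP} proved that this property is equivalent to atomic decomposition, to duality, and to a description of the boundary values of Bergman spaces. Their theorem leaves open for which parameters these properties actually hold. We give a sufficient and a necessary condition, and show that they agree in the cases which have received most attention. The definitions are collected in Section~\ref{sec:2}. Here we describe the problem and the results, starting from the simplest domains.

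\medskip

On the upper half-plane, the Bergman projector associated with the measure $y^{\nu-1}\,\dd x\,\dd y$, $\nu>0$, is bounded on the corresponding $L^p$ space for every $p\in(1,\infty)$. This fails in higher rank. Let $\Omega\subseteq\R^m$ be an irreducible symmetric cone of rank $r\geq2$, with determinant $\det$, and put $\varrho\coloneqq m/r-1$. For $\nu>\varrho$, let $L^p_\nu$ be the Lebesgue space on $\R^m+i\Omega$ for the measure $(\det y)^{\nu-m/r}\,\dd x\,\dd y$, and let $\mathcal P_\nu$ be the orthogonal projector of $L^2_\nu$ onto its holomorphic elements. Conjecture~1 of~\cite{BBGRS} states that $\mathcal P_\nu$ is bounded on $L^p_\nu$ if and only if
\begin{equation}\label{eq:conj}
p_\nu'<p<p_\nu,\qquad p_\nu\coloneqq 2+\frac{\nu+\min(1,\nu)}{\varrho}.
\end{equation}

The problem goes back to B\'ekoll\'e and Bonami~\cite{BB}. The necessity of~\eqref{eq:conj} is known, and so is boundedness for $\max(p,p')<2+\nu/\varrho$; see~\cite{BBPR,BBGR,BBGRS}. In~\cite{BBGR} the question was linked to inequalities of decoupling type. For Lorentz cones, that is, for $r=2$, it was then settled by means of the theorem of Bourgain and Demeter~\cite{BD}; see~\cite{BoN,BGN}. For $r\geq3$ we know of no improvement on the exponent $2+\nu/\varrho$. The analogue of this exponent for homogeneous cones and Siegel domains of type II was obtained in~\cite{NT,Nana,CPbook}.

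\medskip

A general homogeneous Siegel domain of rank $r$ comes with structure constants $m_j,m'_j\geq0$ and $b_j\leq0$, $j=1,\dots,r$. The $b_j$ vanish for tube domains. For $p,q\in(0,\infty]$ define $\vk^\pm(p,q)\in\R^r$ by
\begin{equation}\label{eq:kappa}
\kappa^\pm_j(p,q)\coloneqq\frac{m_j}{2q}+\max\left\{0,\ \frac{m'_j}{2}\Big(\frac1{\min(2,p)}-\frac1q\Big),\ \frac{m'_j}{2q'}-\frac{c_j^\pm}{p}\right\},
\end{equation}
where $1/q'=(1-1/q)_+$ and
\[
c_j^+\coloneqq1+\frac{m'_j}2,\qquad c_j^-\coloneqq 1+\frac{m'_j}2+\frac{m_j}2+\abs{b_j}.
\]
We prove that the boundary values of the Bergman space $A^{p,q}_{\vs}(D)$ fill the natural Besov space if $s_j>\kappa_j^+(p,q)$ for all $j$, and only if $s_j>\kappa_j^-(p,q)$ for all $j$ (Theorem~\ref{teo:bv}). The corresponding statement for Bergman projectors is our main result, Theorem~\ref{teo:main}. With $M\coloneqq\max_jm'_j$, it has the following consequences.
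\begin{itemize}
\item The conjecture~\eqref{eq:conj} holds in every rank, and so does its mixed-norm version (Corollary~\ref{cor:sym}).
\item On every homogeneous tube domain with $M>0$, the unweighted Bergman projector is bounded on $L^p$ if and only if $\max(p,p')<3+4/M$ (Corollary~\ref{cor:unw}). The known sufficient condition was $\max(p,p')<3+2/M$. For the Siegel upper half-space of degree $3$, for instance, the interval $(4/3,4)$ is replaced by the exact interval $(5/4,5)$.
\item On every homogeneous Siegel domain, boundedness is characterized for all $q,\vs,\vs'$ when $\abs{1/p-1/2}\leq1/(M+2)$ (Corollary~\ref{cor:all}).
\end{itemize}
We also determine when the positive operators $P_{\vs',+}$ are bounded (Theorem~\ref{teo:pos}), a question left open by Garrig\'os and Nana~\cite{GN}. We do not obtain a characterization for all domains and all parameters; what remains is described in Remark~\ref{oss:open}.

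The sufficient condition rests on the following observation. Write a point of the dual cone as $t\T t$, with $t$ upper triangular. Once the upper left corner of this matrix is confined to a Whitney cell, its last column lies near a paraboloid whose Hessian depends on the corner. This dependence can be removed by the iteration of Pramanik and Seeger~\cite{PS}, which is also the way from the paraboloid to the light cone in~\cite{BD}. Hence the columns can be decoupled one at a time, each at the cost of a power of the corresponding diagonal entry of $t$. It is essential to keep these $r$ exponents separate. On a symmetric cone the total cost~\eqref{eq:kappa} is then convex in $j$, so that only $j=1$ and $j=r$ matter for scalar weights, and for these indices nothing is lost.

The passage from decoupling to Bergman spaces follows~\cite{BBGR,CPbook}, and the use of random signs for necessary conditions comes from~\cite{BBGR}. We strengthen the known necessary conditions by exploiting the amenability of the triangular group.

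\medskip

Section~\ref{sec:2} contains the notation and the results we quote. Section~\ref{sec:3} deals with positive operators and Section~\ref{sec:4} with decoupling. In Section~\ref{sec:5} we study boundary values, and in Section~\ref{sec:6} we draw the consequences for Bergman projectors.

\section{Preliminaries}\label{sec:2}

Our notation is that of~\cite{CP}. We write $\vs\succ\vs'$ if $s_j>s_j'$ for every $j$, and $p'$ for the exponent conjugate to $\max(1,p)$. The letters $C,c$ denote positive constants which may change from line to line.

\subsection{Homogeneous Siegel Domains}

Let $E$ be a complex Hilbert space of dimension $n$ and $F$ a real Hilbert space of dimension $m$. Let $\Omega\subseteq F$ be an open convex cone without lines, with dual cone $\Omega'\subseteq F'$. Let $\Phi\colon E\times E\to F_\C$ be a hermitian map with $\Phi(\zeta)\coloneqq\Phi(\zeta,\zeta)\in\overline\Omega\setminus\{0\}$ for $\zeta\ne0$. The associated Siegel domain is
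\[
D\coloneqq\{(\zeta,z)\in E\times F_\C\colon\rho(\zeta,z)\in\Omega\},\qquad\rho(\zeta,z)\coloneqq\Im z-\Phi(\zeta).
\]
Homogeneity is expressed by a triangular group $T_+$, acting linearly and simply transitively on $\Omega$, such that for each $t\in T_+$ there is $g_t\in GL(E)$ with $t\cdot\Phi=\Phi\circ(g_t\times g_t)$. The group acts on the right on $F'$, by $\langle\lambda\cdot t,h\rangle=\langle\lambda,t\cdot h\rangle$.

The \v Silov boundary of $D$ is the group $\Nc=E\times F$, with product $(\zeta,x)(\zeta',x')=(\zeta+\zeta',x+x'+2\Im\Phi(\zeta,\zeta'))$. The map $\alpha_t(\zeta,x)\coloneqq(g_t\zeta,t\cdot x)$ is an automorphism of $\Nc$.

\subsection{Matrix Realization}

We apply to $\Omega'$ the realization theorem of Ishi~\cite{Ishi} (see also~\cite[\S3.2]{GI}), in transposed form. There are integers $N_1,\dots,N_r\geq1$ and spaces $V_{jk}$ of real $N_j\times N_k$ matrices, $1\leq j<k\leq r$, such that
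\begin{equation}\label{eq:V}
V_{ij}V_{jk}\subseteq V_{ik},\qquad V_{ij}\T V_{ik}\subseteq V_{jk}\quad(i<j<k),\qquad X\T X\in\R I\quad(X\in V_{jk}),
\end{equation}
and such that the following identifications can be made. The space $F'$ consists of the symmetric block matrices with scalar diagonal blocks and with $(j,k)$ block in $V_{jk}$ for $j<k$. The cone $\Omega'$ consists of its positive definite elements. The upper triangular matrices $t$ with diagonal blocks $t_{jj}I$, $t_{jj}>0$, and with $(j,k)$ block in $V_{jk}$, form a group which acts simply transitively on $\Omega'$ by $\lambda\cdot t=t\T\lambda t$. Conversely, every system~\eqref{eq:V} defines a homogeneous cone in this way.

Since simply transitive triangular groups are conjugate~\cite{Vinberg}, we may take this group as $T_+$. As base points we choose $e_{\Omega'}=I$ and the point $e_\Omega$ such that $\langle\lambda,e_\Omega\rangle=\tr\lambda$. Then
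\[
\langle e_{\Omega'}\cdot t,\tau\cdot e_\Omega\rangle=\abs{t\tau}^2\qquad(t,\tau\in T_+),
\]
where $\abs{\,\cdot\,}$ is the Hilbert--Schmidt norm. The generalized powers and the structure constants are
\[
\Delta^{\vs}(t)=\Delta_\Omega^{\vs}(t\cdot e_\Omega)=\prod_jt_{jj}^{2s_j},\qquad m_j=\sum_{k>j}\dim V_{jk},\qquad m'_j=\sum_{i<j}\dim V_{ij},
\]
and $d_j=-1-(m_j+m'_j)/2$. The vector $\vb$, whose entries are $\leq0$, is such that $\alpha_t$ has Jacobian $\Delta^{-\vb-\vd}(t)$. Thus $c_j^-=-b_j-d_j$ in~\eqref{eq:kappa}.

The left and right Haar measures of $T_+$ are $\dl t=\prod_jt_{jj}^{-1-m_j}\dd t$ and $\dr t=\prod_jt_{jj}^{-1-m'_j}\dd t$, so that $\dr t=\Delta^{(\vm-\vm')/2}(t)\,\dl t$. Up to a constant, $\dl t$ corresponds to the invariant measure $\dd\nu_\Omega(h)=\Delta_\Omega^{\vd}(h)\,\dd h$ under $h=t\cdot e_\Omega$. For every $c>0$,
\begin{equation}\label{eq:gamma}
\int_{\abs t\leq c}\Delta^{\vs}(t)\,\dl t<\infty\iff\int_{T_+}\Delta^{\vs}(t)e^{-c\abs t^2}\dl t<\infty\iff\vs\succ\tfrac12\vm,
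\end{equation}
and the same holds with $\dr t$ and $\vm'$.

\subsection{Lattices}

Fix a lattice $(e_{\Omega'}\cdot t_k)_{k\in K}$ on $\Omega'$ for a $T_+$-invariant metric, and a compact neighbourhood $Q_0$ of the identity in $T_+$ such that the sets $Q_0t_k$ cover $T_+$.

A family in $T_+$ will be called \emph{$L$-sparse} if each set $Q_0t$ contains at most $L$ of its members. The fixed family $(t_k)$ is $L$-sparse for some $L$, and right translations preserve $L$-sparseness. Let $Q\subseteq T_+$ be compact. Each set $Qt$ contains at most $C_QL$ members of an $L$-sparse family $(\tau_k)$, and the sets $Q\tau_k$ have bounded overlap. On $Qt$, the functions $\Delta^{\vs}$ and $\abs{\,\cdot\,}$ are comparable to their values at $t$, uniformly in $t$.

\subsection{Bergman Spaces}

For a function $f$ on $D$ and $h\in\Omega$, set $f_h(\zeta,x)\coloneqq f(\zeta,x+i\Phi(\zeta)+ih)$. The space $L^{p,q}_{\vs}(D)$ is defined by the quasi-norm
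\[
\norm[\big]{h\mapsto\Delta^{\vs}_\Omega(h)\norm{f_h}_{L^p(\Nc)}}_{L^q(\nu_\Omega)},
\]
and $L^{p,q}_{\vs,0}(D)$ is the closure of $C_c(D)$ in it. Their holomorphic elements form the spaces $A^{p,q}_{\vs}(D)$ and $A^{p,q}_{\vs,0}(D)$. If $q<\infty$ and $A^{p,q}_{\vs}(D)\neq\{0\}$, then $\vs\succ\frac1{2q}\vm$. There is a continuous inclusion
\begin{equation}\label{eq:incl}
A^{p,q}_{\vs}(D)\subseteq A^{\infty,q}_{\vs-(\vb+\vd)/p}(D);
\end{equation}
see~\cite[Propositions 3.2 and 3.5]{CPbook}. Put
\[
B^{\vs'}_{(\zeta',z')}(\zeta,z)\coloneqq\Delta_\Omega^{\vs'}\Big(\frac{z-\overline{z'}}{2i}-\Phi(\zeta,\zeta')\Big),
\]
and let $\nu_D$ be the measure with density $\Delta_\Omega^{\vb+2\vd}\circ\rho$. For $\vs'\prec\vb+\vd-\frac12\vm$, the Bergman projector
\[
P_{\vs'}f(\zeta,z)=c_{\vs'}\int_Df\,\overline{B^{\vs'}_{(\zeta,z)}}\,(\Delta_\Omega^{-\vs'}\circ\rho)\,\dd\nu_D
\]
is the orthogonal projector of $L^{2,2}_{(\vb+\vd-\vs')/2}(D)$ onto its holomorphic elements. We say that it is \emph{bounded on} $L^{p,q}_{\vs}(D)$ if it is bounded for the norm of this space on $C_c(D)$. The operator $P_{\vs',+}$ is defined, for every $\vs'\in\R^r$, by the same integral with $\abs{B^{\vs'}_{(\zeta,z)}}$ as kernel and without the constant. Throughout,
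\[
\vs^*\coloneqq\vb+\vd-\vs-\vs'.
\]

\subsection{Besov Spaces and the Extension Operator}

The \emph{spectrum} of a Schwartz function $u$ on $\Nc$ is the smallest closed subset of $F'$ which supports the Fourier transforms of all the functions $u(\zeta,\,\cdot\,)$. We denote by $\Mc[\varphi]$ the Fourier multiplier with symbol $\varphi$ in the variable $x\in F$. It commutes with left translations. If $u$ has spectrum $S$, then $u\circ\alpha_t$ has spectrum $S\cdot t$.

The test space $\Sc_{\Omega,L}(\Nc)$ of~\cite[\S2.5]{CP} consists of CR Schwartz functions with compact spectrum in $\Omega'$. It contains the left translates of the functions
\begin{equation}\label{eq:psi}
(\zeta,x)\mapsto\int_{\Omega'}\varphi(\lambda)e^{i\langle\lambda,x\rangle-\langle\lambda,\Phi(\zeta)\rangle}\,\dd\lambda,\qquad\varphi\in C_c^\infty(\Omega').
\end{equation}
Choose a bounded family $(\varphi_k)$ of non-negative elements of $C^\infty_c(\Omega')$ with $\sum_k\varphi_k(\,\cdot\,t_k^{-1})=1$ on $\Omega'$. On $\Sc_{\Omega,L}(\Nc)$, the quasi-norm of the Besov space $B^{-\vs}_{p,q}(\Nc,\Omega)$ is
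\[
\norm u_{B^{-\vs}_{p,q}}=\norm[\big]{\Delta^{-\vs}(t_k)\norm{u_k}_p}_{\ell^q(K)},\qquad u_k\coloneqq\Mc[\varphi_k(\,\cdot\,t_k^{-1})]u.
\]
In~\cite{CP} the $u_k$ are defined by group convolution; the two definitions agree, as shown in the proof of~\cite[Theorem 6.1]{CP}. If $Q$ is compact and $v_k\in\Sc_{\Omega,L}(\Nc)$ has spectrum in $e_{\Omega'}\cdot Qt_k$, then for finite sums
\begin{equation}\label{eq:synth}
\norm[\Big]{\sum_kv_k}_{B^{-\vs}_{p,q}}\leq C\norm[\big]{\Delta^{-\vs}(t_k)\norm{v_k}_p}_{\ell^q}.
\end{equation}
This follows from bounded overlap and Young's inequality, or its band-limited substitute~\cite[Corollary 4.10]{CPbook} when $p<1$.

We call $(p,q,\vs)$ \emph{admissible} if $\vs\succ\frac1p(\vb+\vd)+\frac1{2q'}\vm'$. This is the case if $\vs\succ\vk^-(p,q)$. For admissible triples, the Cauchy--Szeg\H o integral defines a continuous injection $\Ec\colon B^{-\vs}_{p,q}(\Nc,\Omega)\to\Hol(D)$. Its image is denoted by $\widetilde A^{p,q}_{\vs}(D)$, and the image of the closure of $\Sc_{\Omega,L}(\Nc)$ by $\widetilde A^{p,q}_{\vs,0}(D)$. For $u\in\Sc_{\Omega,L}(\Nc)$ and $h\in\Omega$,
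\begin{equation}\label{eq:E}
(\Ec u)_h=\Mc[e^{-\langle\,\cdot\,,h\rangle}]u,\qquad(\Ec(u\circ\alpha_t))_h=(\Ec u)_{t\cdot h}\circ\alpha_t.
\end{equation}

We shall use two results of Calzi and Peloso. The first one is contained in~\cite[Propositions 2.3 and 4.1]{CP}.

\begin{prop}\label{prop:CP1}
Take $p,q\in(0,\infty]$ and an admissible triple $(p,q,\vs)$ with $\vs\succ\mathbf0$. If $\widetilde A^{p,q}_{\vs,0}(D)\subseteq A^{p,q}_{\vs}(D)$, then $A^{p,q}_{\vs}(D)=\widetilde A^{p,q}_{\vs}(D)$ and $A^{p,q}_{\vs,0}(D)=\widetilde A^{p,q}_{\vs,0}(D)$. These equalities hold whenever
\[
\vs\succ\frac1{2q}\vm+\frac12\Big(\frac1{\min(p,p')}-\frac1q\Big)_+\vm'.
\]
\end{prop}

\begin{prop}\label{prop:CP2}
Take $p,q\in[1,\infty]$, $\vs\in\R^r$ and $\vs'\prec\vb+\vd-\frac12\vm$. Then $P_{\vs'}$ is bounded on $L^{p,q}_{\vs}(D)$ if and only if $(p,q,\vs)$ and $(p',q',\vs^*)$ are admissible and
\[
A^{p,q}_{\vs}(D)=\widetilde A^{p,q}_{\vs}(D),\qquad A^{p',q'}_{\vs^*}(D)=\widetilde A^{p',q'}_{\vs^*}(D).
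\]
In this case $P_{\vs'}$ induces a continuous projector of $L^{p,q}_{\vs}(D)$ onto $A^{p,q}_{\vs}(D)$.
\end{prop}

This is~\cite[Corollary 4.7]{CP}, where admissibility is assumed. That boundedness forces admissibility is part of~\cite[Proposition 5.20]{CPbook}.\footnote{Boundedness implies $B^{\vs'}_{(\zeta,z)}\in A^{p,q}_{\vs}(D)\cap A^{p',q'}_{\vs^*}(D)$. If $q<\infty$, membership in the first space gives $\vs\succ\frac1{2q}\vm$ and the admissibility of $(p',q',\vs^*)$, by~\cite[Proposition 2.41]{CPbook}. The symmetric statement holds if $q>1$. For the endpoints, note that $(p,1,\vs)$ is admissible as soon as $\vs\succ\frac12\vm$.}

\section{Positive Operators}\label{sec:3}

In this section we characterize the boundedness of $P_{\vs',+}$. The sufficiency of the conditions below is known, by Schur's test~\cite{Nana,GN,CPbook}. Their necessity for general vector weights is the question discussed in~\cite{GN}; compare also~\cite[Corollary 3.3]{CP}.

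\begin{teo}\label{teo:pos}
Take $p,q\in[1,\infty]$ and $\vs,\vs'\in\R^r$. Then $P_{\vs',+}$ induces an endomorphism of $L^{p,q}_{\vs}(D)$ if and only if
\[
\vs\succ\frac1{2q}\vm+\frac1{2q'}\vm'\qquad\text{and}\qquad\vs^*\succ\frac1{2q'}\vm+\frac1{2q}\vm'.
\]
\end{teo}

The proof relies on a classical property of amenable groups (cf.~\cite{Pier}). We include the argument in order to fix the modular factor.

\begin{lem}\label{lem:amen}
Take $w\in[1,\infty]$ and a measurable $H\colon T_+\to[0,\infty)$, and put $(f*H)(\tau)\coloneqq\int f(t)H(t^{-1}\tau)\,\dl t$. Then
\[
\sup\big\{\norm{f*H}_{L^w(\dl)}\colon0\leq f\in C_c(T_+),\ \norm f_{L^w(\dl)}\leq1\big\}=\int_{T_+}H\Delta^{(\vm-\vm')/(2w')}\,\dl t.
\]
\end{lem}

\begin{proof}
Put $\chi\coloneqq\Delta^{(\vm-\vm')/2}$, so that $\dr t=\chi(t)\,\dl t$. The operators $R_yf\coloneqq\chi(y)^{1/w}f(\,\cdot\,y^{-1})$ are isometries of $L^w(\dl)$, and
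\[
f*H=\int f(\,\cdot\,y^{-1})H(y)\,\dr y=\int(R_yf)\,H(y)\chi(y)^{1/w'}\,\dl y.
\]
This gives the inequality $\leq$. If $w=\infty$, equality follows by letting $f$ increase to $1$.

Let $w<\infty$. By monotone convergence we may assume that $H$ is bounded and supported in a compact set $Q$. The group $T_+$ is solvable, hence amenable. By Reiter's property, for every $\eps>0$ there is $0\leq G\in C_c(T_+)$ with $\norm G_{L^w(\dr)}=1$ and $\norm{G(\,\cdot\,y^{-1})-G}_{L^w(\dr)}\leq\eps$ for all $y\in Q$. Then $f\coloneqq\chi^{1/w}G$ is a unit vector of $L^w(\dl)$, and $\norm{R_yf-f}_{L^w(\dl)}\leq\eps$ for $y\in Q$. Hence $\norm{f*H}_{L^w(\dl)}\geq(1-\eps)\int H\chi^{1/w'}\dl y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{teo:pos}]
By~\cite[Theorem 3.1]{CP}, the stated property of $P_{\vs',+}$ is equivalent to the boundedness on $L^q(\nu_\Omega)$ of the integral operator with kernel
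\[
(h,h')\mapsto\Delta_\Omega^{\vs}(h)\,\Delta_\Omega^{-\vs-\vs^*}(h+h')\,\Delta_\Omega^{\vs^*}(h').
\]
For $h=\tau\cdot e_\Omega$ and $h'=t\cdot e_\Omega$ the kernel equals $H(t^{-1}\tau)$, where $H(y)\coloneqq\Delta^{\vs}(y)\Delta_\Omega^{-\vs-\vs^*}(e_\Omega+y\cdot e_\Omega)$. By Lemma~\ref{lem:amen}, the operator is bounded if and only if
\[
\int_\Omega\Delta_\Omega^{-\vs-\vs^*}(e_\Omega+h)\,\Delta_\Omega^{\vs+(\vm-\vm')/(2q')}(h)\,\dd\nu_\Omega(h)<\infty.
\]
The beta integral $\int_\Omega\Delta_\Omega^{\vs_1}(e_\Omega+h)\Delta^{\vs_2}_\Omega(h)\,\dd\nu_\Omega(h)$ is finite exactly when $\vs_2\succ\frac12\vm$ and $\vs_1+\vs_2\prec-\frac12\vm'$, by~\cite[Corollary 2.22]{CPbook}. These are the two conditions of the statement.
\end{proof}

\section{Decoupling}\label{sec:4}

In this section we prove a decoupling inequality for the Whitney decomposition of $\Omega'$. For $p\in[2,\infty]$, $q\in[1,\infty]$ and $\mu\in\N$, define
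\[
\beta(\mu)=\beta_{p,q}(\mu)\coloneqq\max\left\{0,\ \frac\mu2\Big(\frac12-\frac1q\Big),\ \frac\mu{2q'}-\frac{\mu+2}{2p}\right\}.
\]
Put $\vbe(p,q)\coloneqq(\beta_{p,q}(m'_j))_j$, so that $\vk^+(p,q)=\frac1{2q}\vm+\vbe(p,q)$.

\begin{teo}\label{teo:dec}
Take $p\in[2,\infty]$, $q\in[1,\infty]$, $\vsi\succ\vbe(p,q)$, a compact set $Q\subseteq T_+$, and $L,R\geq1$. There is $C>0$ with the following property. If $(t_k)$ is any finite $L$-sparse family with $\abs{t_k}\leq R$, and $f_k$ is a Schwartz function on $\Nc$ with spectrum in $e_{\Omega'}\cdot Qt_k$, then
\[
\norm[\Big]{\sum_kf_k}_{L^p(\Nc)}\leq C\norm[\big]{\Delta^{-\vsi}(t_k)\norm{f_k}_{L^p(\Nc)}}_{\ell^q}.
\]
\end{teo}

We need two lemmas. The first one is the theorem of Bourgain and Demeter, in its $\ell^q$ form. On a vector space, `spectrum' means the support of the Fourier transform.

\begin{lem}\label{lem:BD}
Let $W$ be a Euclidean space of dimension $\mu\geq1$. Take $p\in[2,\infty]$, $q\in[1,\infty]$, $L\geq1$ and $\eps>0$. Let $\eta\in(0,1]$, and let $(y_i)$ be an $L^{-1}\eta^{1/2}$-separated family in $W$ with $\abs{y_i}\leq L$. If the Schwartz functions $g_i$ have spectra in
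\[
\{(y,c)\in W\times\R\colon\abs{y-y_i}\leq L\eta^{1/2},\ \abs{c-\abs y^2}\leq L\eta\},
\]
then $\norm{\sum_ig_i}_p\leq C\eta^{-\beta(\mu)-\eps}\norm[\big]{\norm{g_i}_p}_{\ell^q}$, where $C$ depends only on $\mu,p,q,L,\eps$.
\end{lem}

\begin{proof}
For $q=2$ and $2\leq p\leq p_0\coloneqq2+4/\mu$ this is~\cite[Theorem 1.1]{BD}, applied to boundedly many subfamilies with disjoint caps.

Each cap lies in a parallelepiped whose double lies in a cap of the same form with a larger $L$. Hence there are smooth Fourier multipliers $S_i$, supported in these larger caps and uniformly bounded on all $L^p$, with $S_ig_i=g_i$. Consider the operator $(g_i)\mapsto\sum_iS_ig_i$ from $\ell^q(L^p)$ to $L^p$. There are $O(\eta^{-\mu/2})$ indices, so its norm is
\begin{itemize}
\item $O(1)$ for $q=1$ and $p\in\{2,\infty\}$;
\item $O(\eta^{-\eps})$ for $q=2$ and $p\in\{2,p_0\}$;
\item $O(\eta^{-\mu/4-\eps})$ for $q=\infty$ and $p\in\{2,p_0\}$;
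\item $O(\eta^{-\mu/2})$ for $p=q=\infty$.
\end{itemize}
The corresponding points $(1/p,1/q)$ are the vertices of the three polygons on which $\beta_{p,q}(\mu)$ is affine. The assertion follows by complex interpolation.
\end{proof}

When $q\leq p$, decoupling inequalities lift to cylinders. Precisely, let $\pi\colon X'\to Y'$ be a linear surjection, and suppose that $\norm{\sum g_i}_p\leq\norm[\big]{w_i\norm{g_i}_p}_{\ell^q}$ for all Schwartz functions $g_i$ on $Y$ with spectra in given closed sets $S_i$. Then the same inequality holds for Schwartz functions on $X$ with spectra in $\pi^{-1}(S_i)$. Indeed, it suffices to restrict the functions to the cosets of $\pi\T(Y)$ and to integrate, using Minkowski's inequality. We call this the \emph{cylinder principle}.

The second lemma allows the paraboloid to depend on a parameter. Its proof adapts the iteration of~\cite{PS}.

\begin{lem}\label{lem:PS}
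Let $W$ be a Euclidean space of dimension $\mu\geq1$, and let $A$ be a linear map from a finite-dimensional space $Z$ into the self-adjoint operators on $W$. Let $\Kc\subseteq Z$ be a compact set on which $A$ is positive definite. Take $p\in[2,\infty]$, $q\in[1,p]$, $L\geq1$ and $\eps>0$. For $v_0\in W$ and $\delta\in(0,1]$, put
\[
\Theta(v_0,\delta)\coloneqq\big\{\big(z,A(z)v,\langle A(z)v,v\rangle+\omega\big)\colon z\in\Kc,\ \abs{v-v_0}\leq L\delta^{1/2},\ \abs\omega\leq L\delta\big\}.
\]
Let $(v_k)$ be a family in $W$ with $\abs{v_k}\leq L$ and with at most $L$ members in each ball of radius $\delta^{1/2}$. If the Schwartz functions $f_k$ have spectra in $\Theta(v_k,\delta)$, then
\[
\norm[\Big]{\sum_kf_k}_p\leq C\delta^{-\beta(\mu)-\eps}\norm[\big]{\norm{f_k}_p}_{\ell^q},
\]
with $C$ independent of $\delta$, $(v_k)$ and $(f_k)$.
\end{lem}

\begin{proof}
Fix an integer $J\geq1$. Let $\eta\in\{1,4^{-1},4^{-2},\dots\}$ be such that $(\eta/4)^J<\delta\leq\eta^J$.

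\textsc{Step I.} Apply a smooth partition of unity in the frequency variable $z$, adapted to a grid of mesh $\eta$. Only $O(\eta^{-\dim Z})$ of its elements meet $\Kc$, and the associated multipliers are uniformly bounded on $L^p$. At the cost of a factor $C\eta^{-\dim Z}$, we may thus assume that $\abs{z-z_0}\leq C\eta$ on all the spectra, for some $z_0\in\Kc$. Put $A_0\coloneqq A(z_0)$.

\textsc{Step II.} For $i=0,\dots,J$, let $\mathcal D_i$ be the grid of half-open dyadic cubes of side $\eta^{i/2}$ in $W$. For a cube $I$, with centre $v_I$, put $f_I\coloneqq\sum_{v_k\in I}f_k$. We claim that, for $i<J$ and $I\in\mathcal D_i$,
\begin{equation}\label{eq:step}
\norm{f_I}_p\leq C\eta^{-\beta(\mu)-\eps}\norm[\big]{(\norm{f_{I'}}_p)_{I'\in\mathcal D_{i+1},\,I'\subseteq I}}_{\ell^q}.
\end{equation}
Consider the linear surjection $\pi\colon Z\times W\times\R\to W\times\R$ given by
\[
\pi(z,b,c)\coloneqq\Big(\eta^{-i/2}A_0^{-1/2}\big(b-A(z)v_I\big),\ \eta^{-i}\big(c-2\langle b,v_I\rangle+\langle A(z)v_I,v_I\rangle\big)\Big).
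\]
Take a point of the spectrum of $f_{I'}$, with parameters $z,v,\omega$. Put $y\coloneqq\eta^{-i/2}(v-v_I)$ and $y_{I'}\coloneqq\eta^{-i/2}(v_{I'}-v_I)$. Since $\delta\leq\eta^{i+1}$, we have $\abs y\leq C$, $\abs{y-y_{I'}}\leq C\eta^{1/2}$ and $\eta^{-i}\abs\omega\leq L\eta$. As $A(z)=A_0+O(\eta)$, the image of our point under $\pi$ is
\[
\big(A_0^{-1/2}A(z)y,\ \langle A(z)y,y\rangle+\eta^{-i}\omega\big)=\big(A_0^{1/2}y,\ \abs{A_0^{1/2}y}^2\big)+O(\eta).
\]
It therefore lies in a cap as in Lemma~\ref{lem:BD}, centred at $A_0^{1/2}y_{I'}$. These centres are bounded and $c\eta^{1/2}$-separated, uniformly in $z_0\in\Kc$. Thus~\eqref{eq:step} follows from Lemma~\ref{lem:BD} and the cylinder principle.

\textsc{Step III.} Boundedly many cubes of $\mathcal D_0$ contain some $v_k$, and each cube of $\mathcal D_J$ contains $O_J(1)$ of the $v_k$. Iterating~\eqref{eq:step} $J$ times, we obtain the asserted inequality with constant
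\[
C_J\,\eta^{-\dim Z}\eta^{-J(\beta(\mu)+\eps)}\leq C_J\,\delta^{-\beta(\mu)-\eps-(\dim Z)/J}.
\]
Since $\eps$ and $J$ are arbitrary, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{teo:dec}]
\textsc{Step I: reductions.} If $q>p$, then $\vbe(p,q)=\vbe(p,p)+\frac12(\frac1p-\frac1q)\vm'$. Hence $\vsi=\vsi_0+(\frac1p-\frac1q)\vga$ with $\vsi_0\succ\vbe(p,p)$ and $\vga\succ\frac12\vm'$. By sparseness and the right-handed version of~\eqref{eq:gamma},
\[
\sum_k\Delta^{\vga}(t_k)\leq C\int_{\abs t\leq CR}\Delta^{\vga}(t)\,\dr t<\infty.
\]
So this case follows from the case $q=p$ by H\"older's inequality.

Assume from now on that $q\leq p$. By Minkowski's inequality in $\zeta\in E$, it suffices to treat functions on $F$. We argue by induction on $r$, for all systems~\eqref{eq:V}. The case $r=0$ is trivial.

\textsc{Step II: coordinates.} The spaces $V_{jk}$ with $k<r$ form a system of rank $r-1$, with the same numbers $m'_1,\dots,m'_{r-1}$. Let $Z$ be its space of symmetric matrices and $T'$ its triangular group. Let $W\coloneqq\bigoplus_{j<r}V_{jr}$, viewed as a space of block columns, so that $\dim W=m'_r$. By~\eqref{eq:V}, the formula $v\T v=\abs v^2I$ defines a Euclidean norm on $W$, and $W$ is stable under left multiplication by elements of $T'$ and of $Z$. The operator $A(z)\colon v\mapsto zv$ is self-adjoint on $W$, and it is positive definite if $z$ is.

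We write the elements of $F'$ and of $T_+$ as
\[
(z,b,c)\coloneqq\begin{pmatrix}z&b\\ b\T&cI\end{pmatrix},\qquad[t',v,a]\coloneqq\begin{pmatrix}t'&t'v\\0&aI\end{pmatrix},
\]
with $z\in Z$, $b,v\in W$, $c\in\R$, $t'\in T'$ and $a>0$. Matrix multiplication gives
\begin{gather}
[t_1',v_1,a_1]\,[t_2',v_2,a_2]=[t_1't_2',\ v_2+a_2(t_2')^{-1}v_1,\ a_1a_2],\label{eq:law}\\
e_{\Omega'}\cdot[t',v,a]=\big(z,A(z)v,\langle A(z)v,v\rangle+a^2\big),\qquad z=(t')\T t'.\label{eq:chol}
\end{gather}
Write $t_k=[t_k',v_k,a_k]$ and $\vsi=(\vsi',\sigma_r)$, and let $Q'$ be the image of $Q$ in $T'$.

\textsc{Step III: the corner.} Fix a sparse family $(\tau_l)$ in $T'$ and a compact set $Q_0'\subseteq T'$ such that the sets $Q_0'\tau_l$ cover $T'$. Partition the indices $k$ into sets $K_l$ so that $t_k'\in Q_0'\tau_l$ for $k\in K_l$. Then $\abs{\tau_l}\leq CR$ if $K_l\neq\emptyset$. The spectrum of $\sum_{k\in K_l}f_k$ is mapped by $(z,b,c)\mapsto z$ into $I\cdot Q'Q_0'\tau_l$. By the inductive hypothesis and the cylinder principle,
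\[
\norm[\Big]{\sum_kf_k}_p\leq C\norm[\bigg]{\Big(\Delta^{-\vsi'}(\tau_l)\norm[\Big]{\sum_{k\in K_l}f_k}_p\Big)_l}_{\ell^q}.
\]
Since $\Delta^{\vsi'}(\tau_l)$ is comparable to $\Delta^{\vsi'}(t'_k)$ for $k\in K_l$, it remains to prove that, uniformly in $l$,
\begin{equation}\label{eq:last}
\norm[\Big]{\sum_{k\in K_l}f_k}_p\leq C\norm[\big]{a_k^{-2\sigma_r}\norm{f_k}_p}_{\ell^q(K_l)}.
\end{equation}

\textsc{Step IV: the last column.} Multiply all the $t_k$, $k\in K_l$, on the right by $[\tau_l^{-1},0,1]$. This amounts to a linear change of variables in $F$. It preserves sparseness and does not change the last block column of $t_k$. We may therefore assume that $t_k'\in Q_0'$, $\abs{t_k'v_k}\leq R$ and $a_k\leq R$. In particular $\abs{v_k}\leq C$.

For $i\in\N$, put $\delta\coloneqq4^{-i}$ and $K_{l,i}\coloneqq\{k\in K_l\colon R\delta^{1/2}/2<a_k\leq R\delta^{1/2}\}$. We check the hypotheses of Lemma~\ref{lem:PS} for this set of indices. If $k\in K_{l,i}$ and $[\tau',v,a]\in Q$, then by~\eqref{eq:law}
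\[
[\tau',v,a]\,t_k=[\tau't_k',\ v_k+O(\delta^{1/2}),\ O(\delta^{1/2})].
\]
By~\eqref{eq:chol}, the spectrum of $f_k$ lies in $\Theta(v_k,\delta)$, with $\Kc\coloneqq I\cdot Q'Q_0'$ and a fixed constant in place of $L$. Next, if $\abs{v_k-v_0}\leq\delta^{1/2}$, then
\[
t_k=[t_k',\ \delta^{-1/2}(v_k-v_0),\ \delta^{-1/2}a_k]\;[I,v_0,\delta^{1/2}],
\]
and the first factor stays in a fixed compact subset of $T_+$. By sparseness, this happens for boundedly many $k\in K_{l,i}$.

Write $\sigma_r=\beta(m'_r)+2\eps$. Lemma~\ref{lem:PS} now gives
\[
\norm[\Big]{\sum_{k\in K_{l,i}}f_k}_p\leq C\delta^{-\beta(m_r')-\eps}\norm[\big]{\norm{f_k}_p}_{\ell^q(K_{l,i})}\leq C4^{-i\eps}\norm[\big]{a_k^{-2\sigma_r}\norm{f_k}_p}_{\ell^q(K_l)}.
\]
If $W=\{0\}$, the same estimate holds because $K_{l,i}$ has boundedly many elements. Summation over $i$ yields~\eqref{eq:last}.
\end{proof}

\section{Boundary Values}\label{sec:5}

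We now compare the spaces $A^{p,q}_{\vs}(D)$ and $\widetilde A^{p,q}_{\vs}(D)$. From here on, $(t_k)$ is again the lattice fixed in Section~\ref{sec:2}.

\begin{teo}\label{teo:bv}
Take $p,q\in(0,\infty]$ and an admissible triple $(p,q,\vs)$. Then the following hold:
\begin{enumerate}
\item[\textnormal{(1)}] if $\vs\succ\vk^+(p,q)$, then $A^{p,q}_{\vs}(D)=\widetilde A^{p,q}_{\vs}(D)$ and $A^{p,q}_{\vs,0}(D)=\widetilde A^{p,q}_{\vs,0}(D)$;
\item[\textnormal{(2)}] if $A^{p,q}_{\vs}(D)=\widetilde A^{p,q}_{\vs}(D)$, then $\vs\succ\vk^-(p,q)$.
\end{enumerate}
\end{teo}

For $2<p<\infty$, assertion (1) improves~\cite[Proposition 2.3]{CP}. Assertion (2) improves~\cite[Proposition 2.4]{CP} in two ways: the contributions of $\vm$ and $\vm'$ are now added, and the term with $\min(2,p)$ is obtained also for $n>0$. The first improvement comes from the next lemma.

\begin{lem}\label{lem:nec}
Take $0<\ell<q\leq\infty$ and $\vs\in\R^r$. Assume that
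\begin{equation}\label{eq:star}
\norm[\bigg]{\tau\mapsto\Delta^{\vs}(\tau)\Big(\sum_{k\colon\abs{t_k\tau}\leq1}a_k^\ell\Big)^{1/\ell}}_{L^q(\dl)}\leq C\norm[\big]{\Delta^{-\vs}(t_k)a_k}_{\ell^q}
\end{equation}
for all finitely supported families $a_k\geq0$. Then $\vs\succ\frac1{2q}\vm+\frac12(\frac1\ell-\frac1q)\vm'$.
\end{lem}

\begin{proof}
Put $w\coloneqq q/\ell$. Given $0\leq f\in C_c(T_+)$, define
\[
a_k^\ell\coloneqq\int_{Q_0t_k}f(t^{-1})\Delta^{\ell\vs}(t)\,\dr t.
\]
The sets $Q_0t_k$ have the same right Haar measure and bounded overlap. By H\"older's inequality, $\norm{\Delta^{-\vs}(t_k)a_k}_{\ell^q}^\ell\leq C\norm f_{L^w(\dl)}$.

There is $c>0$ such that $\abs{t_k\tau}\leq1$ whenever $t\in Q_0t_k$ and $\abs{t\tau}\leq c$. Let $H$ equal $\Delta^{\ell\vs}$ on $\{\abs t\leq c\}$ and $0$ elsewhere. Since the $Q_0t_k$ cover $T_+$,
\[
\Delta^{\ell\vs}(\tau)\sum_{k\colon\abs{t_k\tau}\leq1}a_k^\ell\geq\int f(t^{-1})H(t\tau)\,\dr t=(f*H)(\tau).
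\]
Thus~\eqref{eq:star} implies $\norm{f*H}_{L^w(\dl)}\leq C\norm f_{L^w(\dl)}$. By Lemma~\ref{lem:amen} and~\eqref{eq:gamma}, $\ell\vs+\frac1{2w'}(\vm-\vm')\succ\frac12\vm$. This is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{teo:bv}, \textnormal{(1)}]
If $p\leq2$ or $q\leq1$, the assertion is contained in Proposition~\ref{prop:CP1}. Assume then that $p\geq2$ and $q\geq1$, and choose $\vsi\succ\vbe(p,q)$ such that $\vs-\vsi\succ\frac1{2q}\vm$.

Take $u\in\Sc_{\Omega,L}(\Nc)$. Then $u=\sum_ku_k$ is a finite sum, and $u_k$ has spectrum in $e_{\Omega'}\cdot Qt_k$ for a fixed compact set $Q$. For $h=\tau\cdot e_\Omega$, put $u_{k,h}\coloneqq\Mc[e^{-\langle\,\cdot\,,h\rangle}]u_k$, so that $(\Ec u)_h=\sum_ku_{k,h}$. We first show that, for some $c>0$,
\begin{equation}\label{eq:damp}
\norm{u_{k,h}}_p\leq Ce^{-2c\abs{t_k\tau}^2}\norm{u_k}_p.
\end{equation}
Let $\varphi\in C_c^\infty(\Omega')$ equal $1$ on $e_{\Omega'}\cdot Q$, and put $h'\coloneqq t_k\cdot h$. After the change of variables $\lambda\mapsto\lambda\cdot t_k$, the relevant multiplier is $\varphi e^{-\langle\,\cdot\,,h'\rangle}$. We have $\langle e_{\Omega'},h'\rangle=\abs{t_k\tau}^2$. Therefore $\abs{h'}\leq C\abs{t_k\tau}^2$, and $\langle\lambda,h'\rangle\geq3c\abs{t_k\tau}^2$ on the support of $\varphi$. The derivatives of the multiplier up to order $m+1$ are then $O(e^{-2c\abs{t_k\tau}^2})$, and so is the $L^1$ norm of its kernel. This proves~\eqref{eq:damp}.

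Put $K_0\coloneqq\{k\colon\abs{t_k\tau}\leq1\}$ and $K_i\coloneqq\{k\colon2^{i-1}<\abs{t_k\tau}\leq2^i\}$ for $i\geq1$. The families $(2^{-i}t_k\tau)_{k\in K_i}$ are sparse and bounded, uniformly in $i$ and $\tau$. Theorem~\ref{teo:dec}, applied to the functions $u_{k,h}\circ\alpha_{2^{-i}\tau}$, and~\eqref{eq:damp} give
\begin{align*}
\norm[\Big]{\sum_{k\in K_i}u_{k,h}}_p&\leq C4^{i(\sigma_1+\dots+\sigma_r)}\norm[\big]{\Delta^{-\vsi}(t_k\tau)\norm{u_{k,h}}_p}_{\ell^q(K_i)}\\
&\leq C2^{-i}\norm[\big]{\Delta^{-\vsi}(t_k\tau)e^{-c\abs{t_k\tau}^2}\norm{u_k}_p}_{\ell^q(K)}.
\end{align*}
Summing over $i$, we obtain
\[
\Delta^{\vs}(\tau)\norm{(\Ec u)_h}_p\leq C\norm[\big]{\Delta^{\vs-\vsi}(t_k\tau)e^{-c\abs{t_k\tau}^2}\,\Delta^{-\vs}(t_k)\norm{u_k}_p}_{\ell^q(K)}.
\]
Take the $L^q(\dl\tau)$ norm. By left invariance,
\[
\norm{\Ec u}_{L^{p,q}_{\vs}(D)}\leq C\norm[\big]{\Delta^{\vs-\vsi}e^{-c\abs{\,\cdot\,}^2}}_{L^q(\dl)}\norm u_{B^{-\vs}_{p,q}}.
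\]
The first norm on the right is finite, by~\eqref{eq:gamma} if $q<\infty$ and because $\vs-\vsi\succ\mathbf0$ if $q=\infty$. By density and Fatou's lemma, $\widetilde A^{p,q}_{\vs,0}(D)\subseteq A^{p,q}_{\vs}(D)$, and Proposition~\ref{prop:CP1} concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{teo:bv}, \textnormal{(2)}]
By the closed graph theorem,
\begin{equation}\label{eq:ext}
\norm{\Ec u}_{L^{p,q}_{\vs}(D)}\leq C\norm u_{B^{-\vs}_{p,q}}\qquad(u\in\Sc_{\Omega,L}(\Nc)).
\end{equation}
If $q<\infty$, then $\vs\succ\frac1{2q}\vm$ because $A^{p,q}_{\vs}(D)\ne\{0\}$. In view of~\eqref{eq:kappa} and Lemma~\ref{lem:nec}, it now suffices to prove~\eqref{eq:star}
\begin{itemize}
\item with $\ell=1$ and with $\vs-(\vb+\vd)/p$ in place of $\vs$, when $q>1$;
\item with $\ell=\min(2,p)$, when $q>\min(2,p)$.
\end{itemize}
Note that the second item also gives $\vs\succ\mathbf0$ when $q=\infty$.

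Let $\psi$ be the function~\eqref{eq:psi}, for a fixed non-zero $\varphi\geq0$. Then $(\Ec\psi)_h(0,0)>0$ for every $h\in\overline\Omega$. By compactness, there is a compact neighbourhood $U$ of the identity of $\Nc$ such that
\begin{equation}\label{eq:low}
\abs{(\Ec\psi)_h}\geq c\quad\text{on }U,\qquad\text{for all }h\in\Omega\text{ with }\langle e_{\Omega'},h\rangle\leq1.
\end{equation}
Put $\alpha_k\coloneqq\alpha_{t_k}$ and $\psi_k\coloneqq\psi\circ\alpha_k$. The $\psi_k$ are again of the form~\eqref{eq:psi}, and~\eqref{eq:synth} applies to linear combinations of their left translates. Fix a finitely supported family $a_k\geq0$. For $h=\tau\cdot e_\Omega$, put $K(h)\coloneqq\{k\colon\abs{t_k\tau}\leq1\}$. By~\eqref{eq:E} and~\eqref{eq:low}, $\abs{(\Ec\psi_k)_h}\geq c$ on $\alpha_k^{-1}(U)$ for $k\in K(h)$.

\textsc{Step I: $\ell=1$.} Take $u\coloneqq\sum_ka_k\psi_k$. All the values $(\Ec\psi_k)_h(0,0)$ are positive, so that $\norm{(\Ec u)_h}_\infty\geq c\sum_{k\in K(h)}a_k$. Moreover $\norm{\psi_k}_p=\Delta^{(\vb+\vd)/p}(t_k)\norm\psi_p$. The first item follows from~\eqref{eq:incl}, \eqref{eq:ext} and~\eqref{eq:synth}.

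\textsc{Step II: $\ell=p<2$.} Choose distinct points $x_k\in F$, and put
\[
u^{(i)}(\zeta,x)\coloneqq\sum_ka_k\frac{\psi_k(\zeta,x-ix_k)}{\norm{\psi_k}_p}\qquad(i=1,2,\dots).
\]
By~\eqref{eq:synth}, $\norm{u^{(i)}}_{B^{-\vs}_{p,q}}\leq C\norm{\Delta^{-\vs}(t_k)a_k}_{\ell^q}$. The translates move apart as the integer $i$ grows, so that for every $h\in\Omega$
\[
\lim_{i\to\infty}\norm{(\Ec u^{(i)})_h}_p^p=\sum_ka_k^p\frac{\norm{(\Ec\psi_k)_h}_p^p}{\norm{\psi_k}_p^p}\geq c\sum_{k\in K(h)}a_k^p.
\]
Now~\eqref{eq:star} follows from~\eqref{eq:ext} and Fatou's lemma.

\textsc{Step III: $\ell=2\leq p$.} Let $U_0$ be a compact neighbourhood of the identity with $U_0U_0^{-1}\subseteq U$. Let $\Gamma\subseteq\Nc$ be maximal among the sets for which the $\gamma U_0$, $\gamma\in\Gamma$, are pairwise disjoint. Then $\Gamma U=\Nc$, and $\sum_{\gamma\in\Gamma}\abs{\psi(\gamma^{-1}\,\cdot\,)}$ is bounded because $\psi$ is a Schwartz function. Put
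\[
B_R\coloneqq\{(\zeta,x)\colon\abs\zeta\leq R,\ \abs x\leq R^2\},\qquad\Gamma_k\coloneqq\{\gamma\in\Gamma\colon\gamma U\cap\alpha_k(B_R)\ne\emptyset\}.
\]
Take $R$ so large that $\Gamma_kU_0\subseteq\alpha_k(B_{2R})$ for the finitely many $k$ with $a_k\ne0$. Then $\Gamma_k$ has at most $C\abs{\alpha_k(B_R)}$ elements, where $\abs{\,\cdot\,}$ denotes Haar measure. With independent random signs $\eps_{k,\gamma}$, define
\[
v_k\coloneqq\sum_{\gamma\in\Gamma_k}\eps_{k,\gamma}\,\psi(\gamma^{-1}\alpha_k(\,\cdot\,)),\qquad u\coloneqq\sum_ka_kv_k.
\]
Each $v_k$ is a combination of left translates of $\psi_k$. It satisfies $\norm{v_k}_\infty\leq C$ and $\norm{v_k}_1\leq C\abs{B_R}$, hence $\norm{v_k}_p\leq C\abs{B_R}^{1/p}$. By~\eqref{eq:ext} and~\eqref{eq:synth}, for every choice of signs,
\[
\norm{\Ec u}_{L^{p,q}_{\vs}(D)}\leq C\abs{B_R}^{1/p}\norm[\big]{\Delta^{-\vs}(t_k)a_k}_{\ell^q}.
\]
On the other hand, if $y\in B_R$, then for each $k$ there is $\gamma\in\Gamma_k$ with $\gamma^{-1}\alpha_k(y)\in U$. By Khintchine's inequality and~\eqref{eq:low},
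\[
\mathbb E\abs{(\Ec u)_h(y)}\geq c\Big(\sum_{k\in K(h)}a_k^2\Big)^{1/2}\qquad(y\in B_R,\ h\in\Omega).
\]
Since $p,q\geq1$, the norm of $\mathbb E\abs{\Ec u}$ in $L^{p,q}_{\vs}(D)$ is at most the expected norm of $\Ec u$. Dividing by $\abs{B_R}^{1/p}$, we obtain~\eqref{eq:star}.
\end{proof}

\section{Bergman Projectors}\label{sec:6}

We can now state the main result. Recall that $\vs^*=\vb+\vd-\vs-\vs'$ and $M=\max_jm'_j$.

\begin{teo}\label{teo:main}
Take $p,q\in[1,\infty]$, $\vs\in\R^r$ and $\vs'\prec\vb+\vd-\frac12\vm$. Then the following hold:
\begin{enumerate}
\item[\textnormal{(1)}] if $\vs\succ\vk^+(p,q)$ and $\vs^*\succ\vk^+(p',q')$, then $P_{\vs'}$ induces a continuous projector of $L^{p,q}_{\vs}(D)$ onto $A^{p,q}_{\vs}(D)$;
\item[\textnormal{(2)}] if $P_{\vs'}$ is bounded on $L^{p,q}_{\vs}(D)$, then $\vs\succ\vk^-(p,q)$ and $\vs^*\succ\vk^-(p',q')$.
\end{enumerate}
\end{teo}

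\begin{proof}
The hypotheses of (1) imply that $(p,q,\vs)$ and $(p',q',\vs^*)$ are admissible. Both assertions then follow from Proposition~\ref{prop:CP2} and Theorem~\ref{teo:bv}.
\end{proof}

By~\cite[Corollary 4.7]{CP}, the same conditions govern the duality and the atomic decomposition of $A^{p,q}_{\vs}(D)$. We now single out the cases in which they give a characterization.

\begin{cor}\label{cor:all}
Take $p,q,\vs,\vs'$ as in Theorem~\ref{teo:main}. If $\abs{1/p-1/2}\leq1/(M+2)$, then $P_{\vs'}$ is bounded on $L^{p,q}_{\vs}(D)$ if and only if
\[
\vs\succ\frac{\vm}{2q}+\Big(\frac1{\min(2,p)}-\frac1q\Big)_+\frac{\vm'}2\qquad\text{and}\qquad\vs^*\succ\frac{\vm}{2q'}+\Big(\frac1{\min(2,p')}-\frac1{q'}\Big)_+\frac{\vm'}2.
\]
If every $j$ satisfies either $m'_j=0$ or $m_j=b_j=0$, then the conditions in Theorem~\ref{teo:main}, \textnormal{(1)}, are necessary and sufficient for all $p$.
\end{cor}

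The last assertion covers the tube domains over the Vinberg cone and over its dual.

\begin{proof}
If $m'_j(p-2)\leq4$, the third entry of the maximum in~\eqref{eq:kappa} does not exceed the second one, for either sign. The hypothesis on $p$ means that this holds for $p$ and $p'$, and for all $j$. For the last assertion, observe that $\kappa_j^+=\kappa_j^-$ if $m'_j=0$ or $m_j=b_j=0$.
\end{proof}

\begin{cor}\label{cor:sym}
Let $D$ be the tube domain over an irreducible symmetric cone of rank $r\geq2$. Put $\varrho\coloneqq m/r-1$ and
\[
\kappa(p,q)\coloneqq\max\left\{\frac\varrho q,\ \varrho\Big(\frac1{\min(2,p)}-\frac1q\Big),\ \frac\varrho{q'}-\frac{\varrho+1}p\right\}.
\]
Identify real numbers with constant vectors in $\R^r$. Then the following hold:
\begin{enumerate}
\item[\textnormal{(1)}] for $p,q\in(0,\infty]$ and $s\in\R$ with $(p,q,s)$ admissible, $A^{p,q}_s(D)=\widetilde A^{p,q}_s(D)$ if and only if $s>\kappa(p,q)$;
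\item[\textnormal{(2)}] for $p,q\in[1,\infty]$, $s\in\R$ and $\nu>\varrho$, the projector $\mathcal P_\nu$ is bounded on $L^{p,q}_s(D)$ if and only if $s>\kappa(p,q)$ and $\nu-s>\kappa(p',q')$;
\item[\textnormal{(3)}] for $p\in[1,\infty]$ and $\nu>\varrho$, the projector $\mathcal P_\nu$ is bounded on $L^p_\nu$ if and only if~\eqref{eq:conj} holds.
\end{enumerate}
\end{cor}

\begin{proof}
All the $V_{jk}$ have the same dimension $a$, and $\Delta_\Omega^{1}$ is a multiple of the determinant (cf.~\cite[Chapter VI]{FK}). Thus $m_j=a(r-j)$, $m'_j=a(j-1)$, $a(r-1)=2\varrho$ and $\vb=\mathbf0$.

By~\eqref{eq:kappa}, $\kappa_j^+$ is a maximum of affine functions of $j$. Its largest value is therefore attained at $j=1$ or at $j=r$. Since $m_1'=0$ and $m_r=0$, we have $\kappa_1^+=\kappa_1^-$ and $\kappa_r^+=\kappa_r^-$. Hence
\[
\max_j\kappa_j^+(p,q)=\max_j\kappa_j^-(p,q)=\kappa(p,q).
\]
Assertion (1) follows from Theorem~\ref{teo:bv}. Since $\mathcal P_\nu=P_{\vd-\nu}$, so that $\vs^*=\nu-s$, assertion (2) follows from Theorem~\ref{teo:main}.

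Finally, $L^p_\nu=L^{p,p}_{\nu/p}(D)$, and (2) gives the conditions $\nu/p>\kappa(p,p)$ and $\nu/p'>\kappa(p',p')$. The first one always holds for $p\leq2$ and fails for $p=\infty$. For $2\leq p<\infty$ it reads $p<2+2\nu/\varrho$ and $p<2+(\nu+1)/\varrho$, that is, $p<p_\nu$. This proves (3).
\end{proof}

\begin{cor}\label{cor:unw}
Let $P$ be the unweighted Bergman projector of a homogeneous Siegel domain $D$ with $M>0$, and take $p\in[1,\infty]$. Then the following hold:
\begin{enumerate}
\item[\textnormal{(1)}] if $\max(p,p')<3+4/M$, then $P$ is bounded on $L^p(D)$;
\item[\textnormal{(2)}] if $\max(p,p')\geq4+4/M$, then $P$ is unbounded on $L^p(D)$;
\item[\textnormal{(3)}] if $D$ is a tube domain, or more generally if $b_j=0$ for some $j$ with $m'_j=M$, then $P$ is bounded on $L^p(D)$ if and only if $\max(p,p')<3+4/M$.
\end{enumerate}
\end{cor}

\begin{proof}
Here $P=P_{\vb+2\vd}$, $q=p$, $\vs=-\vd/p$ and $\vs^*=-\vd/p'$. The inequality $-d_j/p>\kappa_j^\pm(p,p)$ always holds for $p\leq2$ and fails for $p=\infty$. For $2\leq p<\infty$, it is equivalent to
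\[
m'_j(p-4)<4\qquad\text{and}\qquad m'_j(p-3)<4+2(c_j^\pm-c_j^+).
\]
Theorem~\ref{teo:main} then gives (1) and (2).

To prove (3), it suffices to show that $m_j=0$ whenever $m'_j=M$, for then $b_j=0$ implies $c_j^-=c_j^+$. Suppose that there are $k>j$ and a non-zero $Y\in V_{jk}$. For $i<j$, the map $X\mapsto XY$ sends $V_{ij}$ into $V_{ik}$. It is injective, because $(XY)\T XY$ is a positive multiple of $I$ for $X\neq0$, by~\eqref{eq:V}. Hence $m'_k\geq m'_j+\dim V_{jk}>M$, a contradiction.
\end{proof}

\begin{oss}\label{oss:open}
The thresholds $\kappa^+_j(p,q)$ and $\kappa^-_j(p,q)$ can differ only when $m_j'>0$ and $2+4/m'_j<p<\infty$, and then by at most $(m_j/2+\abs{b_j})/p$. We do not know the exact condition inside this gap. It affects general vector weights in rank $r\geq3$, and domains which are not of tube type. In particular, for the irreducible symmetric domains of rank at least $2$ which are not of tube type, Corollary~\ref{cor:unw} only locates the critical exponent in the interval $[3+4/M,\,4+4/M]$.
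\end{oss}

\end{document}
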